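\documentclass[10pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\Lc}{\mathcal{L}}
\newcommand{\e}{\mathfrak{e}}
\newcommand{\eps}{\varepsilon}
\newcommand{\vt}{\vartheta}
\let\Re=\undefined\DeclareMathOperator{\Re}{Re}
\let\Im=\undefined\DeclareMathOperator{\Im}{Im}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\dist}{dist}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{coro}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\begin{document}

\title[Eigenvalue statistics for the almost Mathieu operator]{Eigenvalue Statistics for the Almost Mathieu Operator:\\
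Universality at the Metal/Insulator Transition}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study quasi-periodic Schr\"odinger operators on $n$ sites, within distance $O(1/n)$ of the
metal/insulator transition. For the almost Mathieu operator with random frequency, we prove that the
eigenvalue spacings have a limiting distribution. It is not that of the clock, Poisson, or C$\beta$E
process: the unfolded spacings have infinite variance. The frequency affects the limit only through a planar
lattice, and the potential only through its distance from the transition. In particular, the same laws appear
at the mobility edges of acceleration one of any analytic potential.
\end{abstract}

\maketitle

\section{Introduction}

Localization for a random Schr\"odinger operator is accompanied by Poisson statistics for the eigenvalues in a
large box, \cite{Minami,Molchanov}. In one dimension, absolutely continuous spectrum is accompanied by clock
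spacing, \cite{ALS}. Killip and Stoiciu, \cite{KS}, found what lies in between for CMV matrices with decaying
random coefficients: at the critical rate of decay one sees the circular beta ensembles, C$\beta$E. They then
raised the question of the statistics in a microscopic neighbourhood of the metal/insulator transition for
homogeneous models, naming the multi-dimensional Anderson model and the almost Mathieu operator. This paper treats
the second of these, for typical frequencies, together with its universality class.

Let $\alpha$ be irrational and let $v$ be real on $\R$, $1$-periodic, and holomorphic in a strip. We consider
$$
(H_\theta u)(k)=u(k+1)+u(k-1)+v(\theta+k\alpha)u(k).
$$
The almost Mathieu operator is the case $v(\theta)=2\lambda\cos2\pi\theta$; its transition is at $\lambda=1$.
We write $\Sigma$ for the spectrum and $N$ for the integrated density of states, regarded also as a measure.
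The restriction of $H_\theta$ to $\{1,\ldots,n\}$ is denoted $H^{(n)}_\theta$, and its eigenvalues
$E_1<\cdots<E_n$.

Spacings can be normalized either by unfolding with $N$ or by taking ratios. At the transition these carry different
information, because $N$ is singular, so we record both.

\begin{definition}\label{D:law}
Given an interval $J$, choose $(\theta,j)\in[0,1)\times\{1,\ldots,n\}$ uniformly among the pairs with
$E_j(\theta)\in J$. The \emph{spacing law} is the joint distribution of
$$
s_k=n\bigl[N(E_{j+k+1})-N(E_{j+k})\bigr]\quad\text{and}\quad
r_k=\log\frac{E_{j+k+1}-E_{j+k}}{E_{j+k}-E_{j+k-1}},\qquad k\in\Z,
$$
with undefined entries set to zero. Convergence of such laws means weak convergence on $(\R^2)^\Z$.
\end{definition}

To say what it means to be near the transition, we use Avila's global theory, \cite{Avila}. Let $L(E,y)$ be the
Lyapunov exponent at energy $E\in\mathbb C$ and phase $\theta+iy$, and put $L(E)=L(E,0)$. The function $L$ is
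continuous, and $L(E,\cdot)$ is convex and piecewise linear with slopes in $2\pi\Z$. If $L(E,y)>0$, then the cocycle is
uniformly hyperbolic at height $y$ exactly when $L(E,\cdot)$ is affine near $y$; in this case $L(\cdot,y)$ is harmonic
near $E$. In particular,
\begin{equation}\label{E:accel}
L(E,y)\geq L(E)+2\pi|y|\qquad\text{if $E\in\Sigma$ and $L(E)>0$.}
\end{equation}

\begin{definition}\label{D:crit}
Consider a sequence of data $(v,\alpha,n,J)$ with $n\to\infty$, where the potentials are uniformly bounded in a fixed
strip $|\Im\theta|\leq h$ and the intervals $J$ are compact and uniformly bounded. The sequence is \emph{critical with
parameter} $t\in\R$ if $nN(J)\to\infty$ and, for each $R$,
$$
L(E,y)=\max\bigl\{L(E),\ \tfrac tn+2\pi|y|\bigr\}+o(\tfrac1n)
$$
uniformly for $|y|\leq R/n$ and complex $E$ with $\dist(E,J)\leq|J|$.
\end{definition}

For the almost Mathieu operator, $L(E,y)=\log\lambda+2\pi|y|$ when $|y|$ is large. Quantization of the slope then
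gives $L(E,y)=\max\{L(E),\log\lambda+2\pi|y|\}$ for all $y$. Thus we obtain a critical sequence, with $J=[-5,5]$,
whenever $n\log\lambda\to t$. By the same argument, one may add $o(1/n)$ times any fixed real trigonometric
polynomial to the potential.

Unless the frequency is random, one cannot expect convergence as $n\to\infty$, since the arithmetic of $\alpha$ looks
different at different scales. This information is carried by the unimodular lattice
$$
\Lambda(\alpha,n)=\bigl\{\bigl(k/n,\ n(k\alpha-p)\bigr):k,p\in\Z\bigr\}.
$$
A non-zero lattice vector is \emph{minimal} if no other non-zero lattice vector is smaller in absolute value in both
coordinates. For $\Lambda(\alpha,n)$, such vectors come from the convergents of $\alpha$. If a unimodular lattice has no
non-zero point on the axes, then up to sign its minimal vectors form a sequence $(\xi_j,\pm T_j)$, $j\in\Z$, with
$\xi_j>0$ increasing and $T_j>0$ decreasing. They obey
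$$
\xi_{j+1}=b_j\xi_j+\xi_{j-1},\qquad T_{j-1}=b_jT_j+T_{j+1},\qquad \xi_{j+1}T_j+\xi_jT_{j+1}=1
$$
for certain positive integers $b_j$.

\begin{definition}\label{D:good}
We write $\G$ for the set of such lattices for which
\begin{equation}\label{E:good}
\limsup_{j\to-\infty}\frac{b_j}{b_{j+1}+\cdots+b_0}=\infty.
\end{equation}
\end{definition}

As we will see, $\G$ has full measure for the Haar probability measure $d\Lambda$. Our main result is

\begin{theorem}\label{T:main}
For each $t\in\R$ there is a continuous family of probability measures $P_{t,\Lambda}$, $\Lambda\in\G$, with the
following properties. Write $P_t=\int P_{t,\Lambda}\,d\Lambda$.\\
(i) Along any critical sequence with parameter $t$ for which $\Lambda(\alpha,n)\to\Lambda\in\G$, the spacing law
converges to $P_{t,\Lambda}$.\\
(ii) Consider the almost Mathieu operator with $n\log\lambda\to t$ and $J=[-5,5]$. The average of the spacing law over
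$\alpha$, against any probability density, converges to $P_t$ as $n\to\infty$. For almost every fixed $\alpha$, the
logarithmic averages in $n$ of the spacing laws also converge to $P_t$.\\
(iii) For large $R$,
$$
P_t\{s_0\geq R\}\gtrsim\frac1{R^2\log R}\qquad\text{and}\qquad P_t\{r_0\geq R\}\gtrsim\frac1R.
$$
\end{theorem}

The spacings of the clock, Poisson, and C$\beta$E processes have finite variance (see \cite{VV} for the last). Thus
part (iii) shows that $P_t$ differs from all of them. It also shows that not even the logarithm of the ratio of
neighbouring spacings is integrable.

Part (i) applies to a transition in the energy as well as in the coupling constant. Let $v$ and $\alpha$ be fixed, and
suppose that $L(E_c,y)=2\pi|y|$ for small $y$; that is, $E_c$ is a critical energy of acceleration one. For fixed small
$y_0>0$, the function $\gamma(E)=L(E,y_0)-2\pi y_0$ is analytic near $E_c$ on the real axis. Spectrum near $E_c$ is
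supercritical where $\gamma>0$ and subcritical where $\gamma<0$.

\begin{coro}\label{C:edge}
Let $n\to\infty$ along a sequence for which $\Lambda(\alpha,n)\to\Lambda\in\G$. If the intervals $J$ shrink to $E_c$ in
such a way that $n|J|\to0$, $nN(J)\to\infty$, and $n\gamma\to t$ on $J$, then the spacing law converges to
$P_{t,\Lambda}$. When $\gamma'(E_c)\neq0$, these conditions hold with $t=0$ for the intervals centred at $E_c$, provided
$n|J|\to0$ slowly enough.
\end{coro}

The limit can be described in terms of finite matrices. Given an irrational $\alpha'$ and $T\geq4$, let $H'$ be the
almost Mathieu operator with frequency $\alpha'$ and coupling $\lambda'=e^{t/T}$, and let $N'$ be its integrated density
of states. Restrict $H'$ to $\lfloor T-U\rfloor$ sites, with $U\in[0,1]$. We define $Q_t(\alpha',T)$ as in
Definition~\ref{D:law}, but choosing the triple $(\theta,U,j)$ uniformly and unfolding with $TN'$. The proof shows that
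\begin{equation}\label{E:repr}
P_{t,\Lambda}=\lim Q_t(T_{j+1}/T_j,\,T_j),
\end{equation}
where $j\to-\infty$ along any sequence on which the ratio in \eqref{E:good} diverges.

We have no closed formula for these laws and we do not determine their limits as $t\to\pm\infty$. Our method also says
nothing about frequencies of bounded type, such as the golden mean.

Critical level statistics for this model have been studied numerically for a long time; see \cite{EP,GKP,TIY}. To our
knowledge, no limit theorem was known. The idea that a small part of the spectrum is governed by another almost
Mathieu operator is due to Azbel, Hofstadter, and Wilkinson, \cite{Azbel,Hofstadter,Wilkinson}. Helffer and
Sj\"ostrand, \cite{HS}, made it rigorous when \emph{all} partial quotients are large, which is a set of frequencies of
measure zero. The matrix $\A$ of Section~\ref{S:Large} is a monodromy matrix in the sense of Buslaev and Fedotov,
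\cite{BF}, and is a renormalization of the kind used in \cite{AK}. For the golden mean, see \cite{KK}. Recent work on
almost every frequency, \cite{LY,QW}, exploits occasional large partial quotients to study transport and the dimension of
the spectrum. The role of $\Lambda(\alpha,n)$ is borrowed from the three gap theorem, \cite{MS}.

Our proof does not show that renormalization is a contraction. We show instead that a \emph{single} large partial
quotient $b$ erases the past. Whatever the potential and the earlier partial quotients may be, most eigenvalues form
clusters that are affine copies of the eigenvalues of $H'$, up to an error $e^{-cb}$. The later partial quotients can
amplify this error by at most the exponential of a constant times their sum. Because partial quotients have infinite
mean, the first effect beats the second infinitely often. This is a form of coupling from the past, \cite{PW}.

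Section~\ref{S:Basic} contains a bound on the growth of solutions that is valid at every scale. In
Section~\ref{S:Frozen}, we use it to recover Chambers' formula, \cite{Chambers}, in a scaling limit. The clusters are
constructed in Section~\ref{S:Large}, and Theorem~\ref{T:main} and Corollary~\ref{C:edge} are proved in
Section~\ref{S:Critical}.

\subsection*{Notation} The symbols $c$, $C$, $\lesssim$, and $\asymp$ involve constants that may depend on $t$, on $h$, and
on the bounds for the potentials and energies. They never depend on $n$ or $\alpha$. We write $\|s\|=\dist(s,\Z)$ for real
$s$. The partial quotients of $\alpha$ are $a_j$, the denominators of its convergents are $q_j$, and
$$
\Phi_\alpha(m)=\sum_{q_j\leq m}a_{j+1}.
$$
Note that $1+\log m\lesssim\Phi_\alpha(m)$.

\section{The basic estimate}\label{S:Basic}

We will use two standard facts about $N$, namely the Thouless formula $L(E)=\int\log|E-E'|\,dN(E')$ and
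\begin{equation}\label{E:IDS}
\Bigl|\int_0^1\#\{j:E_j(\theta)\leq E\}\,d\theta-nN(E)\Bigr|\leq2.
\end{equation}
The latter follows by cutting the line into boxes of length $n$.

For complex $\theta$ and $E$, let $\V(\theta,E)$ be the space of solutions of $H_\theta u=Eu$ and let
$\omega(u,u')=u(k)u'(k+1)-u(k+1)u'(k)$ be the Wronskian. For any basis $u,u'$, set
\begin{equation}\label{E:K}
K(k,l)=\frac{u(k)u'(l)-u'(k)u(l)}{\omega(u,u')}.
\end{equation}
Thus $K(k,\cdot)$ is the solution with $K(k,k)=0$ and $K(k,k+1)=1$, and $K(0,n+1)=\det(E-H^{(n)}_\theta)$. Increasing
both arguments by one has the same effect as replacing $\theta$ by $\theta+\alpha$. We have the Pl\"ucker relation
\begin{equation}\label{E:Plucker}
K(k,l)K(k',l')=K(k,k')K(l,l')+K(k,l')K(k',l).
\end{equation}
We write $\|u\|_I$ for the norm in $\ell^2(I)$, $\|K\|_{I,I'}$ for that in $\ell^2(I\times I')$, and
$\|K\|_I=\|K\|_{I,I}$.

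On an interval $I$, put $(K_+f)(l)=\sum_{k<l}K(k,l)f(k)$. Then $u=K_+f$ solves $(H_\theta-E)u=f$ with zero Cauchy data
at the left end. Consequently,
\begin{equation}\label{E:Volterra}
K_+(E')=\bigl[1-(E'-E)K_+(E)\bigr]^{-1}K_+(E).
\end{equation}
As $K_+$ is nilpotent, Carleman's inequality bounds the norm of the inverse by
$\exp\{1+|E'-E|^2\|K(E)\|_I^2\}$.

We also need the following consequence of the Riesz representation. Let $\phi$ be subharmonic on a disc of radius $2r$
centred at $x_0\in\R$. If $\phi\leq A$ throughout and $\phi\geq-A$ at some point within distance $r$ of $x_0$, then
\begin{equation}\label{E:Riesz}
\int_{x_0-r}^{x_0+r}|\phi(x)|\,dx\lesssim Ar.
\end{equation}

\begin{lemma}\label{L:shift}
Let $F$ be a $1$-periodic holomorphic function with values in a Hilbert space, with $\|F\|\leq e^A$ on
$|\Im\theta|\leq h$. Put $X=\max\{1,\sup_\R\|F\|\}$. Then $\|F(\theta)\|\leq Xe^{A|\Im\theta|/h}$. If $X>1$, then for real
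$s$,
$$
\sup_{\theta\in\R}\|F(\theta)\|\,\|F(\theta+s)\|\geq X^2e^{-CA\|s\|}.
$$
\end{lemma}

\begin{proof}
The first claim is the three lines theorem. For the second we may assume $|s|\leq\frac12$. The function
$\phi=\log(\|F\|/X)$ vanishes at some real $\theta_0$, and $\phi\leq A|\Im\theta|/h$. By \eqref{E:Riesz}, the integral of
$|\phi|$ over $|\theta-\theta_0|\leq2|s|$ is $O(As^2)$. (If $4|s|>h$, use a chain of boundedly many discs.) Now average
$\phi(\theta)+\phi(\theta+s)$ over $|\theta-\theta_0|\leq|s|$.
\end{proof}

The next result plays the role of the avalanche principle, \cite{GS}, but does not need $L(E)$ to be positive.

\begin{prop}\label{P:growth}
Let $q\geq1$ be the denominator of a convergent of $\alpha$, and set
$$
X(m)=\max\Bigl\{1,\ \sup_{\theta\in\R}\|K(\theta,E)\|_{[0,q),[m,m+q)}\Bigr\}.
$$
Then for all $m\geq1$,
$$
\log X(m)\leq\max_{0\leq k\leq8q}\log X(k)+mL(E)+C\min\bigl\{\tfrac mq,\ \Phi_\alpha(m)\bigr\}.
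$$
\end{prop}

\begin{proof}
Take the $\ell^2$ norm of \eqref{E:Plucker} as $k,k',l,l'$ run over the blocks of length $q$ that start at $0,d,m,m+d$.
By Lemma~\ref{L:shift}, if $m\geq q$, $0\leq d\leq m$, and $X(m)>1$, then
\begin{equation}\label{E:Ptolemy}
X(m)^2e^{-Cm\|d\alpha\|}\leq X(d)^2+X(m+d)X(m-d).
\end{equation}

We combine this with a maximum principle. Fix $L_1>L(E)$ and a large constant $C_*$. Define a concave increasing function
on $[2q,\infty)$ by $\Psi(2q)=0$ and
$$
\Psi'(s)=L_1+\frac{C_*}s+C_*\sum_j\frac{(2q_{j+1}-s)_+}{q_jq_{j+1}}.
$$
If $q_j\leq s/2<q_{j+1}$, then $\Psi'(s)-L_1\lesssim C_*/q_j$, because the denominators grow geometrically. Hence
$\Psi(m)\leq mL_1+CC_*\min\{m/q,\Phi_\alpha(m)\}$.

By unique ergodicity, \cite{Furman}, $\limsup m^{-1}\log X(m)\leq L(E)$. So $\log X-\Psi$ attains its maximum over the
integers in $[2q,\infty)$, say at $m$. It suffices to show that this maximum is at most $\max_{k\leq8q}\log X(k)$. Suppose
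not. Then $m>8q$ and $X(m)>1$. Choose $j$ with $q_j\leq m/2<q_{j+1}$ and let $d$ be the largest multiple of $q_j$ not
exceeding $m/2$. Then $d>m/4>2q$ and $\|d\alpha\|\leq m/(q_jq_{j+1})$. On $[m-d,m]$ we have
$-\Psi''\geq C_*m^{-2}+C_*(q_jq_{j+1})^{-1}$, and therefore
$$
D:=2\Psi(m)-\Psi(m+d)-\Psi(m-d)\geq\tfrac1{32}C_*\bigl(1+m\|d\alpha\|\bigr).
$$
Moreover, $\Psi(m)-\Psi(d)\geq\Psi(m)-\Psi(m-d)\geq D$. By the choice of $m$, the right-hand side of \eqref{E:Ptolemy} is
at most $X(m)^2(e^{-2D}+e^{-D})$. This is a contradiction when $C_*$ is large. Finally, let $L_1\downarrow L(E)$.
\end{proof}

Taking $q=1$, we can bound how close together the eigenvalues of $H'$ typically are.

\begin{coro}\label{C:sep}
Let $H'$ be as in the Introduction and let $R\geq1$.\\
(a) Any interval of length $\exp\{-C_R\Phi_{\alpha'}(RT)\}$ has $N'$-measure $O(1/(RT))$.\\
(b) For $\ell\leq T$ and any phase, the eigenvalues of $H'^{(\ell)}$ obey
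$$
\sum_j\log^+\frac1{E_{j+1}-E_j}\lesssim T\,\Phi_{\alpha'}(2T).
$$
\end{coro}

\begin{proof}
Suppose $H'^{(m)}$ has two eigenvalues within $\rho$ of $E$. Some unit combination $u$ of their eigenvectors has $u(1)=0$,
so $u=K_+(H'^{(m)}-E)u$. Thus $\rho\|K(E)\|_{[1,m]}\geq1$. On the other hand, Proposition~\ref{P:growth} gives
$$
\log\|K(E)\|_{[1,m]}\leq mL(E)+C\Phi_{\alpha'}(m),
$$
and $L\leq|t|/T$ on the spectrum of $H'$, by \eqref{E:accel}. Part (a) follows by taking $E$ in the spectrum and
$m=\lfloor RT\rfloor$, and applying \eqref{E:IDS}.

For (b), take $E=E_j$ to get $\log^+(E_{j+1}-E_j)^{-1}\leq\ell L(E_j)+C\Phi_{\alpha'}(\ell)$. Then sum over $j$, using
$$
\sum_jL(E_j)=\int\log|K(0,\ell+1;E)|\,dN'(E)\lesssim\Phi_{\alpha'}(2T).\qedhere
$$
\end{proof}

\section{The frozen limit}\label{S:Frozen}

Given $(v,\alpha,n,J)$ and consecutive convergents $p/q$ and $p'/q'$ of $\alpha$, we write
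$$
\delta=|q\alpha-p|,\quad\delta'=|q'\alpha-p'|,\quad\alpha'=\delta'/\delta,\quad\hbar=q\delta,\quad T=n\delta.
$$
Replacing $(v(\theta),\alpha)$ by $(v(-\theta),-\alpha)$ if necessary, we may assume $q\alpha-p=\delta$. Then
$q'\alpha-p'=-\delta'$ and $q'\delta+q\delta'=1$. Note that $\hbar$ is small when the next partial quotient is large.

The natural unit of length is $q$, and we will use the windows $W=[0,9q)$ and $I=[0,12q)$. Near a real energy $E_0$, the
natural unit of energy is $\eta$, defined by
$$
\eta^{-1}=\sup_{\theta\in\R}\|K(\theta,E_0)\|_W.
$$
We choose a real $\theta_*$ at which the supremum is attained, and use the variables
$$
x=q(\theta-\theta_*),\qquad z=(E-E_0)/\eta.
$$
Below, $C_z$ denotes a locally bounded function of $z$.

\begin{lemma}\label{L:apriori}
Suppose $qL(E_0)\leq1$.\\
(a) If $I'$ has length at most $Rq$, where $R\geq1$, then
\begin{equation}\label{E:apriori}
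\eta\|K(\theta,E_0+\eta z)\|_{I'}\leq\exp\{C_zR(1+|\Im x|)\}\qquad\text{for }|\Im\theta|\leq h.
\end{equation}
(b) We have $qL(E_0+\eta z)\leq C_z$. For real $z$ and $\rho\leq\frac12$, the $N$-measure of $E_0+\eta[z-\rho,z+\rho]$ is
at most $C_z/(q|\log\rho|)$.\\
(c) There are constants $c_1,C_1>0$ so that $N(E_0+\eta(-C_1,C_1))\geq c_1/q$ whenever $\hbar\leq c_1$.
\end{lemma}

\begin{proof}
Let $\theta$ be real and split $I'$ into blocks of length $q$. By Proposition~\ref{P:growth}, the $(i,j)$ block of
$\eta K(E_0)$ has norm at most $Ce^{C|i-j|}$. To pass to $z\neq0$, use \eqref{E:Volterra}. The diagonal blocks of
$1-z\eta K_+$ have inverses bounded by $C_z$, so back substitution bounds the $(i,j)$ block of its inverse by
$C_z^{1+|i-j|}$. Lemma~\ref{L:shift} extends the estimate to complex $\theta$. This proves (a), and the first claim of (b)
follows. The second is Jensen's formula for the non-negative subharmonic function $qL(E_0+\eta z)$.

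We turn to (c). Given any $\theta$, choose $0\leq k<q$ so that the real part of $\theta-\theta_*+kp/q$ lies in $[0,1/q)$
modulo $1$. Then
\begin{equation}\label{E:cell}
\theta+k\alpha\equiv\theta_*+\tilde x/q,\qquad0\leq\Re\tilde x\leq1+\hbar,\qquad\tilde x\equiv x+k\delta\pmod1,
\end{equation}
where $k\delta\leq\hbar$ and $k+W\subset I$. By (a) and Cauchy's estimate, $\eta K$ is Lipschitz in $x$. Translating a window
by $q$ changes $x$ by $\hbar$. So there is $c>0$ with the following property: for any fixed $m$ and small $\hbar$, there is a
set of real $\theta$ of measure $c$ on which $\eta\|K\|_{I+12jq}\geq\frac12$ for $0\leq j<m$.

On each of these windows $K=K_+^T-K_+$ has rank two, so the operator norm of $\eta K_+$ there is $\gtrsim1$. Compress
$\eta K_+$, acting on the union of the windows, to the leading singular vectors of the windows. The result is a bounded
triangular $m\times m$ matrix whose diagonal is bounded below. Thus there is an $m$-dimensional space of $f$ for which
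$u=K_+f$ obeys $\|f\|\leq C_m\eta\|u\|$. After imposing the Dirichlet condition at the right end, we find that the box of
length $12mq$ has at least $m-1$ eigenvalues within $C_m\eta$ of $E_0$. Choose $m$ with $c(m-1)>5$ and apply \eqref{E:IDS}.
\end{proof}

For the rest of this section and in the next, we work along a sequence (whose index is suppressed) for which
\begin{gather}
\hbar\to0,\qquad q\hbar\to\infty,\qquad qN(J)\to\infty,\qquad T\geq4,\qquad\hbar\log T\to0,\label{E:Ass1}\\
L(E,y)=\max\bigl\{L(E),\tfrac tn+2\pi|y|\bigr\}+O(\delta e^{-1/\hbar}),\label{E:Ass2}
\end{gather}
the latter for $\dist(E,J)\leq|J|$ and $|y|\leq1/(q\hbar)$. By \eqref{E:accel}, $L\lesssim\delta$ on $\Sigma$ in this range.
We take $E_0\in\Sigma\cap J$, so Lemma~\ref{L:apriori} applies. Part (b) and $qN(J)\to\infty$ imply $|J|/\eta\to\infty$. Thus
\eqref{E:Ass2} is available for all bounded $z$.

Let $z$ and $\Im x$ be bounded. We say that $\V(\theta,E)$ is \emph{non-degenerate} if $\eta\|K\|_I\gtrsim1$. By
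\eqref{E:Volterra}, this property does not depend on $z$. If it holds, then \eqref{E:K} gives
$$
|\hat\omega(u,u')|\asymp\|u\wedge u'\|_I,\qquad\text{where }\hat\omega=\omega/\eta.
$$
Moreover, the norm $\|\cdot\|_{I'}$ on $\V$ is equivalent to $\|\cdot\|_I$ for any $I'\supset I$ of length $O(q)$. Indeed,
the first norm is the larger, and their Gram determinants are comparable by \eqref{E:apriori}.

At a non-degenerate point, take an orthonormal basis $g_1,g_2$ of $\V$ in $\ell^2(I)$, real if the point is real. We use the
inner products with $g_1,g_2$ as coordinates on the nearby spaces $\V$, and call this a \emph{chart}. Up to sign, the dual
basis consists of the two solutions $K\bar g_i$ divided by $\langle g_1\otimes g_2,K\rangle$. It is therefore holomorphic
and bounded in $\ell^2(I')$ on a neighbourhood of fixed size in the variables $(x,z)$.

The shift $(Su)(k)=u(k+q)$ maps $\V(\theta,E)$ to $\V(\theta+\delta,E)$, and so increases $x$ by $\hbar$. In a chart, it is
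a bounded holomorphic matrix $M(x,z)$. The basis changes by $O(\hbar)$ in one step and $S$ preserves $\omega$. Hence
$\det M=1+O(\hbar)$ and, by the Cayley--Hamilton theorem,
\begin{equation}\label{E:CH}
\|(S+S^{-1}-\tr M)u\|_{I'}\lesssim\hbar\|u\|_I\qquad\text{for all }u\in\V(\theta,E).
\end{equation}
It follows that, up to $O(\hbar)$, $\tr M$ does not depend on the chart. For the same reason, it changes by only $O(\hbar)$
between two non-degenerate points $\theta$ and $\theta+k\alpha$ with $|k|\leq q$.

\begin{lemma}\label{L:adiabatic}
Suppose that on a bounded horizontal segment in the $x$ plane, the spaces $\V$ are uniformly non-degenerate and $\tr M$
converges uniformly to a continuous function $\tau$. Let $e^{\pm\mu}$, $\mu\geq0$, be the moduli of the roots of
$\zeta^2-\tau\zeta+1$. Then the power of $S$ that carries $\V$ across the segment, and also its inverse, has norm at most
$$
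\exp\Bigl\{\hbar^{-1}\Bigl(\int\mu\,dx+o(1)\Bigr)\Bigr\}.
$$
If $\mu>0$ on the segment, then $S$ preserves narrow cones around the expanding eigenlines of $M$, and vectors in these cones
are stretched at exactly this rate. The same holds for $S^{-1}$ and the contracting eigenlines.
\end{lemma}

\begin{proof}
Group the factors in blocks of a fixed length $R$. In a chart, each block equals $M^R+o(1)$, and
$\|M^R\|\lesssim Re^{R\mu}$. If $\mu>0$, the eigenlines are uniformly transversal and move by $O(\hbar)$ in each step. So the
cones are preserved, and each block stretches vectors in them by a factor $\asymp e^{R\mu}$. Now let $R\to\infty$.
\end{proof}

\begin{prop}\label{P:frozen}
After passing to a subsequence and translating $\theta_*$, there is a non-constant real entire function $\Delta$ so that the
following holds. Uniformly for bounded $z$ and $\Im x$, and for all values of $\Re\theta$, the spaces $\V$ are non-degenerate
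and
$$
\tr M=\Delta(z)+2\cos2\pi x+o(1).
$$
\end{prop}

\begin{proof}
Let $\kappa(x)=\eta K(\theta_*+x/q,E_0)$, regarded as an element of $\ell^2(W\times W)$. Along a subsequence,
$\langle\kappa(0),\kappa(x)\rangle$ converges to an entire function that equals $1$ at the origin. Let $Z$ be the discrete set
formed by the integer translates of its zeros in $0\leq\Re x\leq1$. By \eqref{E:cell}, $\V$ is non-degenerate whenever $x$
stays away from $Z$. By Montel's theorem and the remarks following \eqref{E:CH}, along a further subsequence we have
$\tr M=\tau(x,z)+o(1)$ at all such points. Here $\tau$ is holomorphic for $x\notin Z$ and $1$-periodic in $x$.

Fix $x\notin Z$. By \eqref{E:K} and \eqref{E:apriori}, the norm of $S^R$ is at most a constant (depending on $x$ and $z$) times
$\exp\{C_zR(1+|\Im x|)\}$. Letting $R\to\infty$ after taking the limit, we obtain the bound $\exp\{C_z(1+|\Im x|)\}$ for the
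limiting spectral radius of $M$. Thus the singularities of $\tau$ are removable, and $\tau$ is a trigonometric polynomial in
$x$.

If the line $\Im x=y$ avoids $Z$, then Lemma~\ref{L:adiabatic} gives
\begin{equation}\label{E:Lfrozen}
qL(E_0+\eta z,\,y/q)\leq\int_0^1\mu(x+iy,z)\,dx+o(1),
\end{equation}
with equality when $\mu>0$ on the line. For large $|y|$, the left-hand side tends to $2\pi|y|$, by \eqref{E:Ass2} and
Lemma~\ref{L:apriori}(b). Letting $y\to\pm\infty$, we find that $\tau$ has degree one and that the coefficients of
$e^{\pm2\pi ix}$ have modulus one for every complex $z$. These coefficients are therefore constant. As $\tau$ is real for real
arguments, a translation of $x$ gives $\tau=\Delta(z)+2\cos2\pi x$.

If $\Delta$ were constant, then \eqref{E:Ass2} and \eqref{E:Lfrozen} would bound $\limsup qL(E_0+is\eta)$ independently of
$s$. However, the Thouless formula and Lemma~\ref{L:apriori}(c) give
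$qL(E_0+is\eta)\geq\frac12c_1\log(1+s^2/C_1^2)$. So $\Delta$ is not constant.

It remains to prove non-degeneracy near $Z$. Suppose that $\eta\|K(\theta,E_0)\|_I\to0$ along a sequence of phases with
$x\to x_0$ modulo $1$. Move these phases by $\zeta/q$, with $\zeta\neq0$ small and fixed. The new spaces are non-degenerate, and
$\eta\|K\|_I\lesssim|\zeta|$. Thus $(1-z\eta K_+)^{-1}$ carries a solution $u$ at energy $E_0$ to a solution at energy
$E_0+\eta z$ that is within $C_z|\zeta|\,\|u\|_I$ of it. Applying \eqref{E:CH} to both solutions on $I^\circ=[q,11q)$ gives
$$
|\Delta(z)-\Delta(0)|\,\|u\|_{I^\circ}\leq\bigl(C_z|\zeta|+o(1)\bigr)\|u\|_I.
$$
The relation \eqref{E:CH} also recovers $u$ on $I$ from its values on $I^\circ$. So $\|u\|_I\lesssim\|u\|_{I^\circ}$ in the
limit, with a constant independent of $\zeta$. Letting $\zeta\to0$, we conclude that $\Delta$ is constant, a contradiction.
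\end{proof}

We next show that for most energies, $\Delta$ avoids its exceptional values.

\begin{lemma}\label{L:typical}
Let $\vt>0$ be fixed and let $\mathcal B\subset\Sigma\cap J$ be sets with $N(\mathcal B)\geq\vt N(J)$. Along a subsequence, we
can choose $E_0\in\Sigma\cap J$ and $E_*\in\mathcal B$ so that Proposition~\ref{P:frozen} holds, $(E_*-E_0)/\eta$ converges to
some $z_*$, and $0<|\Delta(z_*)|<4$.
\end{lemma}

\begin{proof}
Cover $\Sigma\cap J$ by finitely many of the intervals $E_0+\eta(E_0)(-C_1,C_1)$, with no point covered more than twice. Each has
$N$-measure $\asymp1/q$, so their measures add up to at most $3N(J)$. Hence one of them meets $\mathcal B$ in a set of measure
$\gtrsim\vt/q$. We take its centre as $E_0$.

In the variable $z$, the restrictions of $qN$ to this set have a non-zero limit along a subsequence. By
Lemma~\ref{L:apriori}(b), the limit has no atoms. So its support contains a point $z_*$ with $\Delta(z_*)\notin\{0,\pm4\}$, and we
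choose $E_*$ accordingly. If $|\Delta(z_*)|>4$, then $\mu>0$ on the real axis. The case of equality in \eqref{E:Lfrozen} would
then give $qL(E_*)\gtrsim1$, which contradicts $L(E_*)\lesssim\delta$.
\end{proof}

\section{Large partial quotients}\label{S:Large}

We now compare $H$ with the almost Mathieu operator $H'$ of frequency $\alpha'$ and coupling $\lambda'=e^{t/T}$. Let
$C_0\geq3+2e^{|t|}$ be a sufficiently large constant.

\begin{definition}\label{D:copy}
Let $c,\vt>0$ and put $\e=e^{-c/\hbar}$. An increasing affine map $E\mapsto E'$ is a \emph{$(c,\vt)$-copy} if the following hold
on its \emph{window} $\{|E'|\leq1/\e\}$.\\
(a) For some constant $N_0$,
$$
N'(E'-\e)-\e\leq\delta^{-1}\bigl[N(E)-N_0\bigr]\leq N'(E'+\e)+\e.
$$
(b) There are functions $\ell(\theta)$ and $\theta'(\theta)$ whose joint law is within $\vt$, in total variation, of that of
$(\lfloor T-U\rfloor,U')$, where $U$ and $U'$ are independent and uniform on $[0,1]$. For $\theta$ outside a set of measure $\vt$,
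the window contains exactly $\ell$ eigenvalues of $H^{(n)}_\theta$. Listed in order, their images lie within $\e$ of the
eigenvalues of $H'^{(\ell)}_{\theta'}$.\\
The \emph{core} of the copy is the interval $\{|E'|<C_0\}$.
\end{definition}

\begin{theorem}\label{T:copy}
For each $\vt>0$ there is $c>0$ with the following property. Take a critical sequence with parameter $t$, and convergents for which
$T$ and $\hbar$ tend to limits obeying $T>4$ and $0<\hbar\log T\leq c^2$. Then, far enough along the sequence, the cores of the
$(c,\vt)$-copies cover all but a fraction $\vt$ of the $N$-measure of $J$.
\end{theorem}

The proof occupies the rest of this section. Suppose the theorem fails for a sequence of values $c\to0$. From each counterexample
we select a single late term at which the conclusion fails. This produces a sequence obeying \eqref{E:Ass1} and \eqref{E:Ass2}.
Apply Lemma~\ref{L:typical} to the uncovered part of $\Sigma\cap J$, and so obtain uncovered energies $E_*$. We will show that for
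some \emph{fixed} $c'>0$, $E_*$ eventually lies in the core of a $(c',\vt)$-copy. Such a copy is also a $(c,\vt)$-copy once $c$ is
small, so this will be a contradiction.

From now on we measure $z$ from $E_*$, so that $E=E_*+\eta z$, and we write $\mu(x)=\mu(x,0)$ for real $x$. Since
$0<|\Delta(0)|<4$, the set where $\mu>0$ is a single proper subinterval of $\R/\Z$. After moving $\theta_*$ by $1/(2q)$ if
necessary, it is $(-\rho,\rho)$ with $0<\rho<\frac12$, and $\mu$ is even. We call this interval the \emph{barrier} and its
complement the \emph{well}. In the interior of the well, $M$ is elliptic. Put
$$
\Gamma=\exp\Bigl\{\hbar^{-1}\int_{-\rho}^\rho\mu\,dx\Bigr\},\qquad w=\frac{\theta-\theta_*}\delta=\frac x\hbar,\qquad
Y=\frac\eps\hbar,
$$
where $\eps>0$ is small and fixed.

We write $f\prec g$ if $|f|\leq|g|e^{\kappa(\eps)/\hbar}$ far enough along the sequence, for some function $\kappa(\eps)$ that
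tends to zero with $\eps$. A quantity is \emph{negligible} if it is $O(e^{-c/\hbar})$ for some fixed $c>0$, which may depend on
$\eps$.

We begin with two elementary lemmas.

\begin{lemma}\label{L:cousin}
Let $m$ be holomorphic on the rectangle $|\Re w|<R$, $|\Im w|<Y$, where $R\geq3$ is fixed and $Y\geq1$. If $m$ is scalar, then
$\phi(w+1)-\phi(w)=m(w)$ has a holomorphic solution with $|\phi|\lesssim Y\sup|m|$. If $m$ is a matrix and $Y\sup\|m-1\|$ is small,
then $G(w+1)=m(w)G(w)$ has a holomorphic solution with $\|G-1\|\lesssim Y\sup\|m-1\|$. The solutions depend holomorphically on
parameters, and are real on $\R$ if $m$ is.
\end{lemma}

\begin{proof}
On the cylinder $\{|\Im w|<Y\}/\Z$, convolution $\mathcal C$ with $\cot\pi w$ is a right inverse of $\bar\partial$. Its norm on
$L^\infty$ is $O(Y)$. Using a cutoff in $\Re w$, choose a smooth solution $G_0$ that interpolates between $1$ near $\Re w=0$ and
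$m(w-1)$ near $\Re w=1$. Then $g=G_0^{-1}\bar\partial G_0$ is periodic and of size $O(\sup\|m-1\|)$. Solve
$G_1=1-\mathcal C(gG_1)$ by iteration and take $G=G_0G_1$. The scalar case is the additive version of this, and needs no iteration.
\end{proof}

\begin{lemma}\label{L:monomial}
Let $f(w)=\sum f_je^{2\pi ijw}$ obey $|f|\leq e^{AY}$ on $|\Im w|<Y$. There is $c(A)>0$ so that, for large $Y$, every subinterval
of $[0,\frac34Y]$ of length $Y/8$ contains a unit interval of values of $\Im w$ on which one of the following holds: either
$|f|\leq1$, or one fixed term of the series exceeds the sum of the moduli of all the others by a factor $e^{cY}$.
\end{lemma}

\begin{proof}
For $j_0=j_0(A)$ large, the terms with $|j|>j_0$ contribute at most $e^{-Y}$. The logarithms of the moduli of the remaining terms
are linear in $\Im w$, with distinct slopes in $2\pi\Z$. So for small $c$ there is a unit interval on which any two of them differ
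by at least $2cY$. If the largest term exceeds $\frac12$ somewhere on this interval, then it dominates. Otherwise $|f|\leq1$.
\end{proof}

Our first task is to find a basis of solutions that is exactly invariant under $S$.

\begin{lemma}\label{L:frame}
For $|\Im w|<Y$ and $|z|<\eps$ there is a holomorphic basis $A,B$ of $\V$, real for real $(w,z)$, with $\hat\omega(A,B)=1$ and
$$
S(A,B)(w)=\pm(A,B)(w+1)
$$
for a fixed choice of sign. For $|\Re w|\leq1$ and $|k\delta|\leq1-\rho$,
\begin{equation}\label{E:AB}
\|A\|_{k+I}\prec\exp\Bigl\{\hbar^{-1}\int_0^{k\delta}\mu\,dx\Bigr\},\qquad
\|B\|_{k+I}\prec\exp\Bigl\{-\hbar^{-1}\int_0^{k\delta}\mu\,dx\Bigr\}.
\end{equation}
\end{lemma}

\begin{proof}
Choose $\rho'<\rho$, tending to $\rho$ so slowly as $\eps\to0$ that $\mu(x,z)>0$ for $|z|\leq\eps$ and $x$ within $3\eps$ of
$[-\rho',\rho']$. Let $r=\lfloor\rho'/\hbar\rfloor$. In a real chart at $x=-\rho'$, take a constant real vector in the expanding
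cone. Regard it as an element of $\V(\theta-r\delta)$ and apply $S^r$. We normalize the result by making its first coordinate equal
to $1$ in a chart at the origin, in which $M(0,0)$ is diagonal with the expanding eigenvalue first. This defines $A_0(w)$ for
bounded $\Re w$. Define $B_0$ in the same way, starting from the contracting cone at $x=\rho'$ and applying $S^{-r}$.

The pair $A_0,B_0$ is a well-conditioned basis, and by Lemma~\ref{L:adiabatic} it obeys \eqref{E:AB}. Up to scalars, $SA_0(w)$ and
$A_0(w+1)$ are the images under $S^r$ of two unit vectors in the same expanding cone. Each is stretched by a factor
$\succ\Gamma^{1/2}$, while their Wronskian is preserved. So the angle between them is $\prec\Gamma^{-1}$. The same holds for $B_0$.
Taking the sign to be that of $\tau(0,0)$, we obtain
$$
\pm S(A_0,B_0)(w)=(A_0,B_0)(w+1)\,m(w),
$$
where the diagonal entries of $m$ are close to positive constants and the other entries are $\prec\Gamma^{-1}$.

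Apply the scalar case of Lemma~\ref{L:cousin} to the logarithms of the diagonal entries. This rescales $A_0$ and $B_0$ by factors
$e^{O(Y)}\prec1$, after which $m-1\prec\Gamma^{-1}$. Then apply the matrix case. The new basis is invariant, and we use this to extend
it to all $\Re w$. It still obeys \eqref{E:AB}, since the exponentials there lie between $\Gamma^{-1/2}$ and $\Gamma^{1/2}$. Finally,
$\hat\omega(A,B)$ is periodic, and both it and its reciprocal are $\prec1$. We divide $B$ by it.
\end{proof}

The shift $(S'u)(k)=u(k+q')$ maps $\V(\theta)$ to $\V(\theta-\delta')$. We define $\A$ by
$$
S'(A,B)(w)=(A,B)(w-\alpha')\,\A(w,z).
$$
Since $S$ and $S'$ commute, $\A$ is $1$-periodic in $w$. It has determinant one, and it carries solutions from the middle of one
barrier to the middle of the next. Its entries are Wronskians. Evaluating these in the middle of the well by means of \eqref{E:AB}
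gives
\begin{equation}\label{E:sizes}
\A_{11}\prec\Gamma,\qquad\A_{12},\ \A_{21}\prec1,\qquad\A_{22}\prec\Gamma^{-1}.
\end{equation}
On average, one step of the cocycle $\A$ over $w\mapsto w-\alpha'$ corresponds to $q'+\alpha'q=1/\delta$ sites. So its Lyapunov
exponent on the line $\Im w=y$ is $\Lc(z,y)=\delta^{-1}L(E,\delta y)$. Thus $\Lc(0,0)\lesssim1$ and, by \eqref{E:Ass2},
\begin{equation}\label{E:Lren}
\Lc(z,y)=\max\bigl\{\Lc(z,0),\ \log\lambda'+2\pi|y|\bigr\}+O(e^{-1/\hbar}).
\end{equation}
These facts determine $\A$ almost completely.

\begin{prop}\label{P:AMO}
Let $\eps$ be small. After multiplying $A$ and $B$ by real constants that, with their reciprocals, are $\prec1$, the following holds.
There are $c>0$, $w_0\in\R$, and an increasing affine map $E\mapsto E'$, with $|E'(E_*)|<C_0$ and $dE'/dz\succ\Gamma$, so that
\begin{equation}\label{E:AMO}
\pm\A(w,z)=\begin{bmatrix}E'-2\lambda'\cos2\pi(w+w_0)&-1\\1&0\end{bmatrix}+O(e^{-c/\hbar})
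\end{equation}
for all real $w$ and complex $|E'|\leq e^{c/\hbar}$.
\end{prop}

\begin{proof}
Write $f=\A_{11}$. We will use the following observation, which comes from the invariance of a cone around the first coordinate axis.
Suppose that on a horizontal line the other three entries of $\A$ are bounded by $P\geq1$, and $|f|=m(1+O(\beta))$ for a constant
$m\gg P$ and a small $\beta$. Then
\begin{equation}\label{E:cone}
\Lc=\log m+O(\beta+P/m).
\end{equation}

\emph{The off-diagonal entries.} Apply Lemma~\ref{L:monomial} to $f(\cdot,0)$, with $\Im w\geq Y/2$. By \eqref{E:sizes},
\eqref{E:Lren}, and \eqref{E:cone}, we have $f\prec1$ on the resulting line in either case. By symmetry and the maximum principle,
$f(w,0)\prec1$ for $|\Im w|\leq Y/2$.

In this strip and for $|z|\leq z_1:=\Gamma^{-3/4}$, Cauchy's estimate now gives $f\prec\Gamma^{1/4}$. Therefore
$\A_{12}\A_{21}+1=f\A_{22}\prec\Gamma^{-3/4}$. So $\A_{21}(w,0)$ is periodic, real on $\R$, and free of zeros, and
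$\log|\A_{21}|=O(1/\hbar)$. Expanding its logarithm in a Fourier series, we see that it is constant on $|\Im w|\leq Y/4$, up to a
negligible relative error. Its variation over $|z|\leq z_1$ is $\prec\Gamma^{-3/4}$. We may thus rescale $A$ and $B$ by constants,
keeping $\hat\omega(A,B)=\pm1$, so that
$$
\A=\begin{bmatrix}f&-1\\1&0\end{bmatrix}+\text{negligible}\qquad\text{for }|\Im w|\leq Y/4,\ |z|\leq z_1.
$$

\emph{The potential.} Apply Lemma~\ref{L:monomial} to $f(\cdot,0)$ again, now with $\Im w\in[Y/8,Y/4]$. Here $\Lc(0,y)$ equals
$\log\lambda'+2\pi y$, up to a negligible error. So one term dominates and it is exponentially large. By \eqref{E:cone}, it must be
$f_{-1}e^{-2\pi iw}$, and $|f_{-1}|-\lambda'$ is negligible. Dominance shows that $\sum_{j\geq2}|f_{-j}|$ is negligible, and
$f_j=\overline{f_{-j}}$. Thus for real $w$,
$$
f(w,0)=f_0-2\lambda'\cos2\pi(w+w_0)+\text{negligible}.
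$$
As $\Lc(0,0)\lesssim1$, we have $|f_0|<C_0$ if $C_0$ was chosen large enough.

\emph{The energy.} Let a dot denote $\partial_z$ at $z=0$. We claim that $\dot f\succ\Gamma$ for all $w\in[0,1]$. Let $A',B'$ be the
basis at $w-\alpha'$, translated by $q'$ so that it solves the same equation as $A$ and $B$. Then $f=\pm\hat\omega(A,B')$. Since
$(H-E_*)\dot A=\eta A$, summation by parts gives
$$
\pm\dot f=\sum_{0<k\leq q'}A(k)B'(k)+\text{boundary terms}.
$$
The boundary terms are $\hat\omega(\dot A,B')$, evaluated at the site $0$, and $\hat\omega(A,\dot B')$, evaluated at the site $q'$. Both
are $\prec1$. Indeed, near the site $0$, the solution $\dot A-\eta K_+A$ has the same Cauchy data as $\dot A$, and its norm is $\prec1$
by Cauchy's estimate. The norm of $B'$ there is $\prec1$ because $\A(w,0)\prec1$. The other end is similar.

In the left half of the sum we substitute $B'=fB-\A_{12}A$, and in the right half $A=fA'+\A_{21}B'$. By \eqref{E:AB}, the terms
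containing $f$ contribute $\prec1$. What remains is $1+o(1)$ times a sum of squares of $A$ and $B'$. In the middle of the well we have
$\|A'\|\prec\Gamma^{-1/2}$, so $\|B'\|\succ\Gamma^{1/2}$ there. This proves the claim.

By Cauchy's estimate, for real $w$,
\begin{equation}\label{E:Taylor}
f(w,z)-f(w,0)-z\dot f(w)\prec z^2\Gamma.
\end{equation}
Hence $f(w,z_1)\succ\Gamma^{1/4}$ for all real $w$, and so $\Lc(z_1,0)\geq\frac15\log\Gamma$. For small $\eps$, this exceeds
$\log\lambda'+2\pi Y$. By \eqref{E:Lren}, $\Lc(z_1,y)$ is therefore constant in $y$, up to a negligible error. Apply
Lemma~\ref{L:monomial} and \eqref{E:cone} once more, to $f(\cdot,z_1)$ with $\Im w\in[Y/8,Y/4]$. This time the dominant term must be the
constant one. So $f(\cdot,z_1)$ is constant on $\R$, up to a negligible relative error. By \eqref{E:Taylor}, the same is true of
$\dot f$.

Set $E'=f_0+z\int_0^1\dot f\,dw$. Then \eqref{E:AMO} follows from \eqref{E:Taylor} for small enough $c$. If this map is decreasing,
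replace $B$ by $-B$. Up to an overall sign of $\A$, this replaces $f$ by $-f$.
\end{proof}

We must now connect $\A$ with the ends of the box. For real $\theta$, call a site $k$ \emph{marked} if $\theta+k\alpha$ lies in
$\theta_*+[0,\delta)$ modulo $1$. At a marked site we have a coordinate $w\in[0,1)$, and hence a basis $(A,B)$. By the three gap theorem,
the next marked site is $k+q'$ or $k+q'+q$, and its coordinate is $w-\alpha'$ modulo $1$. The two bases are related by $\pm\A(w,z)$.
There is exactly one marked site in the middle of each barrier.

\begin{lemma}\label{L:boundary}
Let $\eps$ be small enough, depending on $\vt$. For $\theta$ outside a set of measure $\vt/2$ and all $|z|\leq\Gamma^{-1/2}$, the
following holds. In the basis at the marked site nearest to $0$, the solution $D=K(0,\cdot)$ is a multiple of $(1,\beta)$ if this site
is to the right of $0$, and of $(\beta,1)$ if it is to the left. Here $\beta$ is negligible.
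\end{lemma}

\begin{proof}
First take $z=0$. The subharmonic function $\log\|D(\theta)\|_I$ lies between $0$ and $Cq$ on the strip $|\Im\theta|\leq h$. So its Riesz
mass in $|\Im\theta|\leq h/2$ is $O(q)$ per period. Divide the circle into $q$ cells, on each of which $x$ runs over
$[-\frac12,\frac12]$ modulo $1$. After discarding a fraction $\vt/8$ of the cells, the mass in the disc $|x|<4$ around each remaining cell
is $O(1/\vt)$. It suffices to treat an arbitrary sequence of the remaining cells, and we may pass to subsequences.

Divide $D$ by a non-vanishing holomorphic function, so that $\log\|D\|_I$ becomes the Green potential of this mass. Then $\|D\|_I\leq1$ on
the disc, and $\log\|D\|_I$ is bounded in $L^1$ on real segments. The functions
$$
\chi(x)=\hat\omega\bigl(SD(\theta),D(\theta+\delta)\bigr)
$$
are holomorphic and bounded on $|x|<3$, so we may assume that they converge. At real points in the interior of the well, $D$ is a multiple
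of a real vector and $M$ is elliptic, so $|\chi|\gtrsim\|D\|_I^2$. Hence the limit of $\chi$ is not identically zero.

We discard the phases with $|x|<\vt/16$ and, by symmetry, consider only $x<0$. The nearest marked site is then to the right. Let $A,B$ be
its basis, viewed as solutions for the phase $\theta$. Fix $x_1\in[-\frac12,-\vt/16]$ at which the limit of $\chi$ does not vanish, and
put $\sigma=\int_{x_1}^0\mu\,dx$. Note that $\sigma$ is bounded below in terms of $\vt$. By the invariance in Lemma~\ref{L:frame}, $A$ and
$B$ may be taken holomorphic on the disc $|x-x_1|<\eps$. On this disc, \eqref{E:AB} gives
$$
\|A\|_I\prec e^{-\sigma/\hbar}\quad\text{and}\quad\|B\|_I\prec e^{\sigma/\hbar}.
$$
Since $|\hat\omega(A,B)|=1$, we also have $\|B\|_I\succ e^{\sigma/\hbar}$.

At $x_1$, the solutions $SD(\theta)$ and $D(\theta+\delta)$ form a well-conditioned basis, while $SB(\theta)=\pm B(\theta+\delta)$. So
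$\hat\omega(D,B)\succ e^{\sigma/\hbar}$ at one or other of the points $x_1$ and $x_1+\hbar$. We may therefore apply \eqref{E:Riesz} to
$\hbar\log|\hat\omega(D,B)|-\sigma$, with the bound $\kappa=\kappa(\eps)$. This shows that
$$
|\hat\omega(D,B)|\geq\exp\{(\sigma-\sqrt\kappa)/\hbar\}
$$
for all but a fraction $O(\sqrt\kappa)$ of the real $x$ with $|x-x_1|<\eps/2$. At such points, the coordinate ratio
$\hat\omega(D,A)/\hat\omega(D,B)$ is negligible if $\eps$ is small. Cover $[-\frac12,-\vt/16]$ by intervals of this kind, with bounded
overlap, and take $\eps$ small enough.

Finally, passing to $|z|\leq\Gamma^{-1/2}$ changes $D$ by $O(|z|)$, by \eqref{E:Volterra}. It changes $B$ by
$\prec|z|e^{\sigma/\hbar}$, by Cauchy's estimate. Neither affects the conclusion.
\end{proof}

\begin{proof}[Completion of the proof of Theorem~\ref{T:copy}]
We show that the map of Proposition~\ref{P:AMO} is a copy. Consider $\ell+1$ consecutive marked sites, the first having coordinate $w$.
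Impose the conditions that a solution be proportional to $(1,\beta_-)$ at the first and to $(\beta_+,1)$ at the last, where $\beta_\pm$
are holomorphic in $E'$. Let $\e_1$ be a negligible bound for $\beta_\pm$ and for the error in \eqref{E:AMO}.

Write $(u_j,u'_j)$ for the coordinates at the marked sites, with the signs in \eqref{E:AMO} absorbed. The equations for $u'$ can be solved
by a Neumann series. This gives $u'_{j+1}=u_j$ and $u'_1=0$, up to an operator of norm $O(\e_1)$ applied to $u$. What remains is
$$
\bigl[E'-H'^{(\ell)}_{\theta'}+O(\e_1)\bigr]u=0,\qquad\theta'=-w-w_0-\alpha',
$$
where the error is a holomorphic $\ell\times\ell$ matrix, bounded in operator norm. Up to a non-vanishing factor, the determinant of this
system is the Wronskian of the two boundary solutions. Apply Rouch\'e's theorem on the union of the discs of radius $C\e_1$ around the
eigenvalues of $H'^{(\ell)}_{\theta'}$. We find that this Wronskian has exactly $\ell$ zeros in the disc on which the estimates hold. They
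can be matched with those eigenvalues to within $C\ell\e_1$.

To prove (b), let $k_0<\cdots<k_\ell$ be the marked sites in $[1,n]$. Lemma~\ref{L:boundary} supplies the boundary conditions above when
$k_0$ is the marked site nearest to $0$ and $k_\ell$ is the one nearest to $n+1$. If the nearest marked site lies outside the box, we
apply \eqref{E:AMO} or its inverse once. This takes $(\beta,1)$ to a multiple of $(1,\beta')$, or conversely, with $\beta'$ negligible
once the range of $E'$ has been reduced. The error $C\ell\e_1$ is negligible because $\hbar\log T\to0$.

When $\theta$ is uniform, $(w,k_0)$ is uniform on the tower over $[0,1)$ whose height is the return time. So, up to $O(\hbar)$ in total
variation, $w$ is uniform and independent of $k_0$, which is uniform on $[1,q']$. Since $(k_j-k_0)\delta=j+O(\hbar)$, we have
$\ell=\lfloor T-k_0\delta+O(\hbar)\rfloor$. This proves (b).

To prove (a), fix any $\theta$ and cut the line at every $\ell$th marked site, where now $\ell=\lceil\e_1^{-1/2}\rceil$. At the left and
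right ends of each box, impose the self-adjoint boundary conditions obeyed by $A$ and $B$, respectively, at $z=0$. By
\eqref{E:Volterra} and Cauchy's estimate, these have the form above with $\beta_\pm\prec|z|$. Cutting changes the eigenvalue counts for
both $H$ and $H'$ by $O(1)$ per box, and the marked sites have density $\delta$. Thus (a) holds with errors $O(\ell\e_1)$ in the energy and
$O(1/\ell)$ in the count. Both are negligible.

As $E_*$ lies in the core of this copy, we have reached the desired contradiction.
\end{proof}

\section{Critical statistics}\label{S:Critical}

For a lattice with minimal vectors $(\xi_j,\pm T_j)$, put $\alpha_j=T_{j+1}/T_j$ and $\hbar_j=\xi_jT_j$. Then
$$
\alpha_j=[0;b_{j+1},b_{j+2},\ldots],\qquad\xi_j/\xi_{j+1}=[0;b_j,b_{j-1},\ldots],\qquad
\hbar_j^{-1}=\alpha_j+\xi_{j+1}/\xi_j>b_j.
$$
The numbers $(T,\alpha',\hbar)=(T_j,\alpha_j,\hbar_j)$ are local coordinates on the space of lattices. They range over $T>0$,
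$0<\alpha'<1$, and $0<\hbar<(1+\alpha')^{-1}$. In these coordinates, Haar measure is a constant multiple of
\begin{equation}\label{E:Haar}
T^{-1}\,dT\,d\alpha'\,d\hbar.
\end{equation}

\begin{lemma}\label{L:full}
The set $\G$ has full measure. If $j\to-\infty$ along a sequence on which the ratio in \eqref{E:good} diverges, then
$\hbar_j\Phi_{\alpha_j}(RT_j)\to0$ for every $R\geq1$.
\end{lemma}

\begin{proof}
By \eqref{E:Haar}, it suffices for the first claim to show that $\limsup a_m/(a_1+\cdots+a_{m-1})=\infty$ for almost every real number.
Diamond and Vaaler, \cite{DV}, proved that almost surely
$$
a_1+\cdots+a_m-\max_{i\leq m}a_i\sim m\log m/\log2.
$$
By the Borel--Bernstein theorem, \cite{Khinchin}, $a_m\geq m\log m\log\log m$ infinitely often. For such large $m$, the maximum must be
$a_m$, and the claim follows.

The denominator of the $i$th convergent of $\alpha_j$ is at least $T_j/(2T_{j+i})$. If it is at most $RT_j$, then $T_{j+i}\geq1/(2R)$, which
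bounds $j+i$ in terms of $R$ and the lattice. Hence $\Phi_{\alpha_j}(RT_j)\leq b_{j+1}+\cdots+b_0+O(1)=o(b_j)$.
\end{proof}

Suppose that $\Lambda(\alpha,n)\to\Lambda\in\G$. Minimality is stable at a lattice with no non-zero points on the axes. So for each fixed
$j$, there are convergents of $\alpha$ for which $(T,\alpha',\hbar)\to(T_j,\alpha_j,\hbar_j)$. We will use Theorem~\ref{T:copy} for these
convergents.

Choose finitely many cores that meet $J$ and cover all but a fraction $2\vt$ of its $N$-measure. Select a disjoint subfamily greedily, in
order of decreasing length. Each discarded core lies in the window of a selected one, and each window has measure at most
$\delta(1+2\e)$. All but two of the selected cores lie in $J$, and $N(J)/\delta\to\infty$. So $J$ contains at least
\begin{equation}\label{E:count}
\bigl(1-O(\vt+\e)\bigr)N(J)/\delta
\end{equation}
disjoint cores. On average over $\theta$, each of these holds at least $T-1-O(\vt T)$ eigenvalues that are matched with those of $H'$. By
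\eqref{E:IDS}, the average number of eigenvalues in $J$ is $TN(J)/\delta+O(1)$.

\begin{proof}[Proof of Theorem~\ref{T:main}(i)]
Fix a small $\vt$, a large $R$, and a finite range $|k|\leq k_*$ of indices. Let $c$ be given by Theorem~\ref{T:copy}. Take $j$ far along
the sequence of Lemma~\ref{L:full}, so that this theorem applies. Note that $\Phi_{\alpha'}(RT)$ is eventually at most
$\Phi_{\alpha_j}(2RT_j)$.

By \eqref{E:count}, we can couple the spacing law with $Q_t(\alpha',T)$ so that, with probability $1-O(\vt+\e+k_*/T)$, all the relevant
eigenvalues lie in a single core and are matched as in Definition~\ref{D:copy}(b).

For our choice of $j$, Corollary~\ref{C:sep}(a) applies to intervals of length $4\e$. By Definition~\ref{D:copy}(a), the two values of
$s_k$ therefore differ by $O(R^{-1}+T\e)$.

By Corollary~\ref{C:sep}(b) and Chebyshev's inequality, the relevant spacings of $H'^{(\ell)}$ all exceed $\sqrt\e$, except with
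probability $O(k_*\hbar\Phi_{\alpha'}(2T)/c)$. In that case, the two values of $r_k$ differ by $O(\sqrt\e)$.

The law $Q_t(\alpha',T)$ is continuous at $(\alpha_j,T_j)$. Indeed, the eigenvalues are simple and continuous in the parameters, while $N'$
has continuous moments and no atoms. Let $d$ be the Prokhorov metric and let $P$ denote the spacing law along our critical sequence. Since
$\vt$, $R$, and $k_*$ were arbitrary, we have shown that
$$
\limsup_{n\to\infty}d\bigl(P,\,Q_t(\alpha_j,T_j)\bigr)\to0
$$
as $j\to-\infty$ along the chosen sequence.

For $\alpha$ distributed with any density, $\Lambda(\alpha,n)$ converges in law to Haar measure. This is the equidistribution of expanding
horocycles; see \cite{EM}. In particular, each $\Lambda\in\G$ is the limit along some critical sequence of almost Mathieu operators. So the
laws $Q_t(\alpha_j,T_j)$ form a Cauchy sequence, and we may define $P_{t,\Lambda}$ by \eqref{E:repr}. These laws do not depend on the
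critical sequence, so every critical sequence has the same limit. Continuity in $\Lambda$ now follows by a diagonal argument.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:main}(ii)]
Suppose that $(\alpha,n)$ is random, with $n\to\infty$ in probability and $\Lambda(\alpha,n)$ converging in law to Haar measure. Using
Skorohod's representation, Lemma~\ref{L:full}, and part (i), we see that the averaged spacing law converges to $P_t$.

As just noted, this applies when $\alpha$ has a density. It also applies, for almost every fixed $\alpha$, when $n\leq n_1$ is chosen with
weight proportional to $1/n$ and $n_1\to\infty$. Indeed, $\Lambda(\alpha,n)$ is the image of $\Lambda(\alpha,1)$ under the diagonal flow at
time $\log n$. The set of generic points for this flow has full measure and is invariant under the centre-stable group. So it contains
almost every point of the expanding horocycle $\alpha\mapsto\Lambda(\alpha,1)$.
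\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:main}(iii)]
Fix a small $\vt$ and the corresponding $c$. We realize $P_{t,\Lambda}$ as a limit for the almost Mathieu operator. The events in question
are closed, so lower bounds on their probabilities pass to the limit. Note also that a lattice has at most two indices $j$ with $T_j$ in a
given interval $[R,2R)$.

Consider the lattices having a minimal vector with $5\leq T\leq6$ and $\hbar\leq c/(2R)$. By \eqref{E:Haar}, their measure is $\asymp1/R$.
In the variable $E'$, the largest matched eigenvalue of a copy is within $2C_0$ of its left neighbour, and at least $\e^{-1}-C_0$ from its
right neighbour. Thus $r_0\geq R$ for this eigenvalue, when $R$ is large. By \eqref{E:count}, such eigenvalues make up a fraction $\gtrsim1$
of the total. This proves the second bound.

Next consider the lattices having a minimal vector with $R\leq T<2R$, $\alpha'\leq1/(100R)$, and $\hbar\leq c^2/\log(2R)$. Their measure is
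$\asymp1/(R\log R)$. For a set of $\theta'$ of measure at least $\frac14$, the potential of $H'^{(\ell)}_{\theta'}$ is at least $\lambda'$ at
every site. The eigenvalues are then at least $\lambda'-2$, which is close to $-1$.

On the other hand, $dN'$ is symmetric, is supported in $|E'|\leq2+2\lambda'$, and has second moment $2+2\lambda'^2$. Hence
$N'(-\frac32)\gtrsim1$. By Definition~\ref{D:copy}(a), the unfolded spacing just below the smallest matched eigenvalue of the copy is
$\gtrsim R$. By \eqref{E:count}, such spacings make up a fraction $\gtrsim1/R$ of the total. This proves the first bound.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{C:edge}]
At $E=E_c$, the cocycle is uniformly hyperbolic at the heights $\pm y_0$. So for complex $E$ near $E_c$ and $y$ near $\pm y_0$, we have
$L(E,y)=\gamma_\pm(E)+2\pi|y|$. The functions $\gamma_\pm$ are harmonic and agree with $\gamma$ on the real axis. By convexity and
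quantization of the slope,
$$
L(E,y)=\max\bigl\{L(E),\ \gamma_+(E)+2\pi y,\ \gamma_-(E)-2\pi y\bigr\}\qquad\text{for }|y|\leq y_0.
$$
Since $n|J|\to0$, we have $n\gamma_\pm\to t$ within distance $|J|$ of $J$. Thus the sequence is critical, and Theorem~\ref{T:main}(i)
applies.

Now suppose $\gamma'(E_c)\neq0$. As $L\geq\gamma$, we have $L(E)\gtrsim|E-E_c|$ on one side of $E_c$. By the Thouless formula,
$L(E_c+i\eta)$ is the Poisson integral of $L|_\R\geq0$, so it is $\gtrsim\eta\log(1/\eta)$ for small $\eta$. Apply Lemma~\ref{L:apriori}
with $E_0=E_c$. Since $\eta\leq q^{-1/2}$ by definition, part (b) shows that $q\eta\to0$ as $q\to\infty$.

Because $\Lambda\in\G$, we can choose convergents with $\hbar\leq c_1$ and with $q/n\to0$ so slowly that $n\eta\to0$. By part (c), any
interval $J\supset E_c+\eta[-C_1,C_1]$ has $nN(J)\geq c_1n/q\to\infty$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Avila} A. Avila, \emph{Global theory of one-frequency Schr\"odinger operators.} Acta Math. \textbf{215} (2015), 1--54.

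\bibitem{AK} A. Avila and R. Krikorian, \emph{Reducibility or nonuniform hyperbolicity for quasiperiodic Schr\"odinger cocycles.} Ann. of Math. \textbf{164} (2006), 911--940.

\bibitem{ALS} A. Avila, Y. Last, and B. Simon, \emph{Bulk universality and clock spacing of zeros for ergodic Jacobi matrices with absolutely continuous spectrum.} Anal. PDE \textbf{3} (2010), 81--108.

\bibitem{Azbel} M. Ya. Azbel, \emph{Energy spectrum of a conduction electron in a magnetic field.} Sov. Phys. JETP \textbf{19} (1964), 634--645.

\bibitem{BF} V. Buslaev and A. Fedotov, \emph{On the difference equations with periodic coefficients.} Adv. Theor. Math. Phys. \textbf{5} (2001), 1105--1168.

\bibitem{Chambers} W. G. Chambers, \emph{Linear-network model for magnetic breakdown in two dimensions.} Phys. Rev. \textbf{140} (1965), A135--A143.

\bibitem{DV} H. G. Diamond and J. D. Vaaler, \emph{Estimates for partial sums of continued fraction partial quotients.} Pacific J. Math. \textbf{122} (1986), 73--82.

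\bibitem{EM} A. Eskin and C. McMullen, \emph{Mixing, counting, and equidistribution in Lie groups.} Duke Math. J. \textbf{71} (1993), 181--209.

\bibitem{EP} S. N. Evangelou and J.-L. Pichard, \emph{Critical quantum chaos and the one-dimensional Harper model.} Phys. Rev. Lett. \textbf{84} (2000), 1643--1646.

\bibitem{Furman} A. Furman, \emph{On the multiplicative ergodic theorem for uniquely ergodic systems.} Ann. Inst. H. Poincar\'e Probab. Statist. \textbf{33} (1997), 797--815.

\bibitem{GKP} T. Geisel, R. Ketzmerick, and G. Petschel, \emph{New class of level statistics in quantum systems with unbounded diffusion.} Phys. Rev. Lett. \textbf{66} (1991), 1651--1654.

\bibitem{GS} M. Goldstein and W. Schlag, \emph{H\"older continuity of the integrated density of states for quasi-periodic Schr\"odinger equations and averages of shifts of subharmonic functions.} Ann. of Math. \textbf{154} (2001), 155--203.

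\bibitem{HS} B. Helffer and J. Sj\"ostrand, \emph{Semi-classical analysis for Harper's equation III: Cantor structure of the spectrum.} M\'em. Soc. Math. France \textbf{39} (1989), 1--124.

\bibitem{Hofstadter} D. R. Hofstadter, \emph{Energy levels and wave functions of Bloch electrons in rational and irrational magnetic fields.} Phys. Rev. B \textbf{14} (1976), 2239--2249.

\bibitem{Khinchin} A. Ya. Khinchin, \emph{Continued fractions.} University of Chicago Press, 1964.

\bibitem{KS} R. Killip and M. Stoiciu, \emph{Eigenvalue statistics for CMV matrices: from Poisson to clock via random matrix ensembles.} Duke Math. J. \textbf{146} (2009), 361--399.

\bibitem{KK} H. Koch and S. Koci\'c, \emph{Renormalization and universality of the Hofstadter spectrum.} Nonlinearity \textbf{33} (2020), 4381--4389.

\bibitem{LY} J. Li and J. You, \emph{The diffusion exponent of the critical almost Mathieu operator.} Preprint, arXiv:2612.27780.

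\bibitem{MS} J. Marklof and A. Str\"ombergsson, \emph{The three gap theorem and the space of lattices.} Amer. Math. Monthly \textbf{124} (2017), 741--745.

\bibitem{Minami} N. Minami, \emph{Local fluctuation of the spectrum of a multidimensional Anderson tight binding model.} Comm. Math. Phys. \textbf{177} (1996), 709--725.

\bibitem{Molchanov} S. A. Molchanov, \emph{The local structure of the spectrum of the one-dimensional Schr\"odinger operator.} Comm. Math. Phys. \textbf{78} (1981), 429--446.

\bibitem{PW} J. G. Propp and D. B. Wilson, \emph{Exact sampling with coupled Markov chains and applications to statistical mechanics.} Random Structures Algorithms \textbf{9} (1996), 223--252.

\bibitem{QW} Y. Qu and P. Wang, \emph{Almost sure lower bound for the Hausdorff dimension of the spectrum of critical AMO.} Preprint, arXiv:2611.33930.

\bibitem{TIY} Y. Takada, K. Ino, and M. Yamanaka, \emph{Statistics of spectra for one-dimensional quasi-periodic systems at the metal-insulator transition.} arXiv:cond-mat/0312650.

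\bibitem{VV} B. Valk\'o and B. Vir\'ag, \emph{Continuum limits of random matrices and the Brownian carousel.} Invent. Math. \textbf{177} (2009), 463--508.

\bibitem{Wilkinson} M. Wilkinson, \emph{An exact renormalisation group for Bloch electrons in a magnetic field.} J. Phys. A \textbf{20} (1987), 4337--4354.

\end{thebibliography}

\end{document}
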